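\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\sE}{\mathsf E}
\newcommand{\Gp}{\widehat\Gamma_p}
\newcommand{\End}{\operatorname{End}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[Frobenius Structure of Quantum Cohomology]{Frobenius Structure and Weights of Quantum Cohomology of Projective Varieties}
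\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any smooth projective variety. We prove that, for all large primes $p$, the big quantum connection of $X$ has a $p$-adically convergent Frobenius structure whose constant term is given by the $p$-adic Gamma class. No positivity of $c_1(X)$ is assumed. In exchange one has to make a mirror transformation, which is trivial in degrees less than $p$. We show that the Frobenius structure acts on the formal, usually divergent, flat sections at the irregular ends of the K\"ahler moduli space. This gives a theorem of the fixed part for quantum cohomology and a vanishing theorem for descendant invariants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The quantum connection of a toric bundle splits into copies of that of the base \cite{Koto}, and there are similar decompositions for projective bundles \cite{IK} and blowups \cite{Iritani}. The gauge transformations in these theorems are divergent series, and they are controlled by explicit oscillatory integrals. For an arbitrary variety the quantum connection still splits formally along the spectrum of the Euler vector field \cite{KKPY}, but no integral is available to relate the summands to the large radius limit. Over $\mathbb C$ even convergence is established only for special varieties, as in \cite{Koto,Iritani-GKM}. The general bounds of \cite{McLean} are factorial in the degree.

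Mirror symmetry predicts that the quantum connection is a Gauss--Manin connection, so it should have a $p$-adic Frobenius structure. Bai, Pomerleano and Seidel \cite{BPS} conjectured this for the small quantum connection of a Fano manifold, with the $p$-adic Gamma class as constant term, and proved it for toric Fano manifolds and Grassmannians. A version for Calabi--Yau threefolds is studied in \cite{BLP}. These settings exclude variables of negative degree. Such variables occur in the big quantum cohomology of every variety of dimension at least two, and in small quantum cohomology when there are $K$-positive rational curves.

Here we construct the Frobenius structure in general, and use it to relate formal flat sections to the large radius limit.

Let $X$ be a smooth complex projective variety of dimension $n\ge1$, let $H=H^{\rm ev}(X;\Q)$, and let $\deg$ be half the cohomological degree. We write $Q^d$ for a monomial in the Novikov variables and the bulk variables $x$. It has a positive degree $|d|$ and a homogeneous degree $c(d)$; for a curve class $\beta$ we have $c(\beta)=c_1(X)\cdot\beta$. Let $\bL(\tau,z)$ be the fundamental solution, $\tau(x)$ the bulk parameter, and $\ell$ the $H^2$-valued logarithm of the Novikov variables. Details are in Section \ref{ss:qc}. For a prime $p$, with valuation $v$ normalized by $v(p)=1$, put
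\[
\sigma(Q^d)=Q^{pd}/(p!)^{c(d)},\qquad \sigma(\log Q^d)=p\log Q^d-c(d)\log_p((p-1)!).
\]
Let $\Gp=\prod_i\Gamma_p(\xi_i)$, where $\xi_i$ are the Chern roots of $T_X$ and $\Gamma_p$ is the Taylor series of Morita's Gamma function at $0$.

\begin{theorem}[Section \ref{ss:proof}]\label{thm:main1}
Let $\varepsilon>0$. For every sufficiently large $p$ there are a homogeneous change of variables $\tau'\in H\otimes\Q_p[\![Q]\!]$ and a homogeneous gauge transformation $G\in\End(H)\otimes\Q_p[z][\![Q]\!]$, which agree with $\tau(x)$ and $\mathrm{Id}$ in degrees $|d|<p$, with the following property. Put $F=\bL(\tau',z)G|_{z=1}$ and define $\Phi\in\End(H)\otimes\Q_p[\![Q]\!]$ by
\[
p^{\deg}\,\Gp^{-1}\,e^{\ell}F=(e^\ell F)^\sigma\,\Phi .
\]
Then the coefficients of $Q^d$ in $p^{-\deg}\Phi$ and in its inverse have valuation at least $-\varepsilon|d|/p$.
\end{theorem}

By its definition $\Phi$ identifies the quantum connection with its pullback by $\sigma$; the content of the theorem is the estimate. For the small quantum cohomology of a Fano manifold, homogeneity forces $\tau'=0$ and $G=\mathrm{Id}$, and $\Phi$ converges beyond Dwork's radius $v(Q^d)=c(d)/(p-1)$. For large $p$, and up to the choice of the lift $\sigma$, this is the overconvergence conjectured in \cite{BPS}. In general the correction cannot be omitted (Example \ref{ex:needed}).

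We next move away from the large radius limit. Let $A$ be an ample real class, extended by positive weights on the bulk variables, and put $D=A-c$. In small quantum cohomology this is the adjoint class $A+K_X$. Assume that $D$ is generic, and let $\K_D$ be the field of series $\sum f_dQ^d$, $f_d\in\Q$, on whose support $D\cdot d$ tends to $+\infty$. Negative powers of the variables are allowed. Let $\cV_D$ be the space of solutions $R\colon H\to\K_D[\log Q]$ of the quantum differential equations at $z=1$, and let $N_a$ be the logarithms of monodromy. When $D$ is not nef, the connection is typically irregular in the direction $D$, and the elements of $\cV_D$ diverge.

A homology class $\Gamma\in H^\vee$ defines a solution $R_\Gamma=\Gamma\circ e^\ell\bL(\tau(x),1)$ at the large radius limit. We call
\[
\cF_D=\{\Gamma\in H^\vee\mid R_\Gamma\in\cV_D\}
\]
the \emph{fixed part}.

\begin{theorem}[Proposition \ref{prop:phi}, Section \ref{ss:slopes}]\label{thm:main2}
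For every sufficiently large $p$, the Frobenius structure induces an automorphism $\varphi$ of $\cV_D\otimes\Q_p$ with $N_a\varphi=p\varphi N_a$. Its slopes are non-negative. If $X$ is not uniruled, the part of slope less than $2$ is spanned by the $R_\Gamma$ with $\Gamma\in\cF_D\cap(H_0(X)\oplus H_2(X))$.
\end{theorem}

Letting $p$ tend to infinity, we obtain statements over $\Q$.

\begin{theorem}[Sections \ref{ss:fixed} and \ref{ss:support}]\label{thm:main3}
{\rm(1)} The fixed part $\cF_D$ is a graded subspace of $H^\vee$.

{\rm(2)} Let $R\in\cV_D$ and let $\alpha\in H$ be homogeneous. Every monomial $Q^d$ in $R(\alpha)$ satisfies $D\cdot d\ge-\deg\alpha$. If $X$ is not uniruled and $\deg\alpha>0$, it satisfies $D\cdot d\ge1-\deg\alpha$.
\end{theorem}

Part (1) corresponds to the fact that the invariant part of a variation of Hodge structure is a Hodge substructure.

\begin{corollary}\label{cor:gap}
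Let $\gamma\in H$ be a class, not necessarily homogeneous. Suppose that $\sum_k\langle\alpha,\gamma\psi^k\rangle_{0,2,\beta}=0$ for all $\alpha\in H$ whenever $c_1(X)\cdot\beta$ is sufficiently large. Then $\langle\alpha,\gamma\psi^k\rangle_{0,2,\beta}=0$ for every $k$ and every homogeneous $\alpha$ as soon as $c_1(X)\cdot\beta>\deg\alpha$.
\end{corollary}

For $c_1(X)\cdot\beta>0$, let $E_\beta=\mathrm{ev}_*(\psi^{c_1(X)\cdot\beta-1}\cap[\overline{\mathcal M}_{0,1}(X,\beta)]^{\rm vir})$. This is a divisor class supported on the curves of class $\beta$. At the large radius limit, $R_{[\mathrm{pt}]}$ is in the image of $N_a$ exactly when the divisor class $a$ is non-zero. The next corollary therefore says that $\cV_D$ behaves as if the divisors $E_\beta$ with $D\cdot\beta<0$ had been contracted.

\begin{corollary}\label{cor:div}
Let $X$ be non-uniruled, and consider small quantum cohomology. If $a$ is in the span of the classes $E_\beta$ with $D\cdot\beta<0$, then $R_{[\mathrm{pt}]}\notin N_a\cV_D$.
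\end{corollary}

\begin{remark}
The geometric input is the adelic characterization of quantum $K$-theory by Givental and Tonita \cite{GT}, in the permutation-equivariant form of \cite{GivX}. The idea that Frobenius structures and $p$-curvature come from $q$-difference equations at roots of unity appears, for quasimaps, in \cite{Smirnov,KS,BL}. The main new step here is Proposition \ref{prop:gauge}, which makes cohomology the leading term of $K$-theory in the presence of variables of negative degree. Birkhoff factorization is used much as in \cite{Koto}. Proposition \ref{prop:transfer} is a transfer theorem in the style of Dwork and Christol.
\end{remark}

\begin{remark}
We treat only even cohomology and large $p$, and we prove nothing about convergence or Stokes matrices over $\mathbb C$. Corollary \ref{cor:div} is motivated by the question whether Kodaira dimension is a symplectic invariant (see \cite{Wu}). We do not settle that question: we could not show that every divisor contracted by the minimal model program lies in the span of the $E_\beta$.
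\end{remark}

Section 2 recalls quantum cohomology and quantum $K$-theory. Theorem \ref{thm:main1} is proved in Section 3. In Section 4 we construct $\varphi$. Section 5 contains the remaining proofs and three examples.

\section{Genus-Zero Gromov--Witten Theory}

Throughout, $C$ denotes a positive constant independent of $p$, which may change from line to line.

\subsection{Quantum Connection}\label{ss:qc}

Fix a homogeneous basis $\{\phi_i\}$ of $H$ with $\phi_0=1$. Fix any set $I$ of indices with $\deg\phi_i\ge2$, and put $\tau(x)=\sum_{i\in I}x_i\phi_i$. The empty set gives small quantum cohomology. The largest $I$ gives big quantum cohomology, by the string and divisor equations.

Let $N=N_1(X)\oplus\Z^I$, where $N_1(X)$ is the lattice of curve classes modulo torsion. Let $N_+\subset N$ consist of the $d=(\beta,m)$ with $\beta$ effective and all $m_i\ge0$. With $\omega$ a very ample class, put
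\[
Q^d=Q^\beta x^m,\qquad |d|=\omega\cdot\beta+\sum m_i,\qquad c(d)=c_1(X)\cdot\beta+\sum m_i(1-\deg\phi_i).
\]
We have $|c(d)|\le C|d|$ on $N_+$. Power series in $Q$ are supported on $N_+$, and $f_d$ denotes the coefficient of $Q^d$ in $f$. For $a\in N^\vee_\Q$ let $\bar a\in H^2$ be its divisor component and let $\partial_aQ^d=(a\cdot d)Q^d$. The class $\ell$ is the linear form in the symbols $\log Q$ with $\partial_a\ell=\bar a$.

The fundamental solution is
\[
\bL(\tau,z)\alpha=\alpha+\sum_{\beta,k,j}\frac{Q^\beta}{k!}\Big\langle\alpha,\frac{\phi^j}{z-\psi},\tau,\dots,\tau\Big\rangle_{0,k+2,\beta}\phi_j .
\]
It satisfies $\bL(\tau,z)1=1+\tau/z+O(z^{-2})$ and
\begin{equation}\label{eq:L}
z\partial_{\tau_i}\bL(\tau,z)=\bL(\tau,z)\circ(\phi_i\star_\tau),\qquad
\bL(\tau+b,z)=e^{b/z}\bL(\tau,z)|_{Q^\beta\to e^{b\cdot\beta}Q^\beta}
\end{equation}
for $b\in H^2$. By the first equation,
\begin{equation}\label{eq:pole}
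\text{the terms of order $k$ in $\eta$ of $\bL(\tau,z)^{-1}\bL(\tau+\eta,z)$ are $O(z^{-k})$.}
\end{equation}
We abbreviate $\bL=\bL(\tau(x),z)$. Then $(z\partial_a+\bar a)\bL=\bL\,C_a$, where $C_a$ is quantum multiplication by $\bar a+\partial_a\tau(x)$.

If an endomorphism $T$ of $H$ raises $\deg$ by $e$, we give the monomial $Q^dz^kT$ the \emph{weight} $c(d)+k+e$. Cohomology classes act by cup product. Then $\bL$ has weight $0$ and $C_a$ has weight $1$. In particular $c(d)\le n+1$ on the support of $C_a$. In Theorem \ref{thm:main1}, ``homogeneous'' means that $\tau'$ has weight $1$ and $G$ has weight $0$. A series is \emph{filtered} if all its monomials have non-negative weight, and then $\gr$ denotes its part of weight $0$. The map $\gr$ is multiplicative.

\subsection{Quantum $K$-Theory}

We identify topological $K^0(X)\otimes\Q$ with $H$ by the Chern character. Let $\Lambda$ be a complete $\lambda$-algebra with augmentation ideal $\Lambda_+$, in which $\Psi^k(Q^d)=Q^{kd}$. For $t\in H\otimes\Lambda_+$ put
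\[
S_t\,\alpha=\alpha+\sum_{\beta,k,j}Q^\beta\Big\langle\frac{V^j}{1-qL},\alpha,t,\dots,t\Big\rangle^{S_k}_{0,k+2,\beta}V_j .
\]
Here $\{V_j\}$ and $\{V^j\}$ are dual bases of $K^0(X)/\text{torsion}$, and the brackets are the permutation-equivariant $K$-theoretic invariants \cite{GivIII,GivX}.

Suppose that $t=\sum_\nu t_\nu W_\nu$ with $W_\nu\in K^0(X)$. Decomposing into isotypic components for the symmetric groups, we get
\begin{equation}\label{eq:schur}
S_t=\sum_{\beta,\lambda}S_{\beta,\lambda}(q)\,Q^\beta\prod_\nu s_{\lambda_\nu}(t_\nu),
\end{equation}
where the $s_{\lambda_\nu}$ are Schur functions. Each $S_{\beta,\lambda}$ is a rational function with poles at roots of unity. Its Taylor coefficients at $q=0$ are integer matrices in the basis $\{V_j\}$, since they are Euler characteristics. The terms with $\beta=0$ and $k=1$ add up to $t/(1-q)$.

Let $g(u)$ be a power series with $g(0)\equiv1$ modulo $y$, and let $f$ be a primitive of $\log g$. With $b_k$ the Bernoulli numbers, $b_1=-1/2$, put
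\[
\sE_y[g]=\prod_{i=1}^n\exp\sum_{k\ge0}\frac{b_k}{k!}(-y)^{k-1}\big(f^{(k)}(\xi_i)-f^{(k)}(0)\big).
\]
Up to a scalar, this is the Euler--Maclaurin expansion of $\prod_i\prod_{j\ge1}g(\xi_i+jy)$. Its factor $\sE(\xi)$ for one Chern root satisfies $\sE(\xi-y)=g(\xi)\sE(\xi)$. We set
\[
\Delta=\sE_z\Big[\frac u{1-e^{-u}}\Big]=\Delta_+e^{-\tau_0/z}.
\]
Here $\Delta_+$ is a power series in $z$, and $\tau_0$ has components only in $\deg\ge2$. Both factors are filtered and have $\gr=1$. Near a primitive $m$-th root of unity $\zeta$ we write $q^m=e^{-y}$ and set
\[
h(u)=\prod_{j=0}^{m-1}(1-q^{-j}e^{-u}),\qquad
\Delta_\zeta=\theta_m\,\sE_y\Big[\frac{1-e^{-mu}}{h(u)}\Big],
\]
where $\theta_m=\prod_i(1-e^{-m\xi_i})/(m(1-e^{-\xi_i}))$. Since $h(u)\equiv1-e^{-mu}$ modulo $y$, the class $\Delta_\zeta$ is regular and invertible at $y=0$.

\begin{theorem}[{\cite{GT}, \cite[Theorem 1]{GivX}}]\label{thm:adelic}
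{\rm(1)} There is $\tau_t\in\tau_0+H\otimes\Lambda_+$ such that, expanding at $q=e^{-z}=1$, we have $S_t=\Delta\,\bL(\tau_t,z)\,P$ with $P$ an invertible power series in $z$.

{\rm(2)} Expanding at $q=\zeta$, we have $S_t=\Delta_\zeta\,\Psi^m(S_t)\,P_\zeta$ with $P_\zeta$ an invertible power series in $y$. Here $\Psi^m(S_t)$ is obtained from the expansion at $q=1$ by applying $\Psi^m$ to $\Lambda$, conjugating by $m^{\deg}$, and putting $z=my$.
\end{theorem}

\begin{remark}
The cited theorem is about values of the $J$-function. We take all its inputs $\mathbf t_r$ equal to $t$ and differentiate in $\mathbf t_1$. Then the columns of $S_t$ lie in a tangent space $T$ of the fake cone, and also in $\Delta_\zeta\Psi^m(T)$. The fake cone is $\Delta$ times the cohomological one, so $T$ is spanned by the columns of $\Delta\bL(\tau_t,z)$. The matrices $P$ and $P_\zeta$ are invertible because they are unipotent modulo $\Lambda_+$.

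Up to an invertible scalar, our $\Delta_\zeta$ is the expansion of the exponential in \cite{GivX}, which is $\prod_i\prod_{j\ge0}(1-q^{jm^2}e^{-m\xi_i})/(1-q^je^{-\xi_i})$. The class $\theta_m$ comes from $j=0$. We use only that $\theta_p$ is independent of $q$, is $p$-integral for large $p$, and has constant term $1$. So conventions about this factor play no role.
\end{remark}

\begin{lemma}\label{lem:denom}
Let $k=\omega\cdot\beta+\sum_\nu|\lambda_\nu|$. Then $\big((1-q)\cdots(1-q^k)\big)^CS_{\beta,\lambda}$ has entries in $\Z[q]$.
\end{lemma}

\begin{proof}
Embed $X$ in a projective space by $\omega$. The bundle $L$ is pulled back from a smooth moduli stack of stable maps to that space, of dimension at most $Ck$. Hence the pole at $q=1$ has order at most $Ck$. Now take the $t_\nu$ to be free $\lambda$-variables of degree one. By Theorem \ref{thm:adelic}(2), the pole at a primitive $m$-th root of unity has order at most $C\lfloor k/m\rfloor$. So the product in the statement is a polynomial, and its expansion at $q=0$ is integral.
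\end{proof}

\section{Convergence of $\Phi$}

We will recover quantum cohomology as the leading term of $S_t$ at $q=1$. Integrality bounds $S_t$ on the boundary of a $p$-adic disc that contains both $1$ and the $p$-th roots of unity. After removing the poles at the latter by Theorem \ref{thm:adelic}(2), we can bound the leading term by Cauchy's inequality.

\subsection{Definitions}

We fix a large constant $M$, depending only on the data of Section \ref{ss:qc}. We then fix $\delta>0$ with $\delta<1/M$ and $\delta<1/(2n)$, and take $p$ large. In this section the constants $C$ are also independent of $\delta$. For large $p$ the bases $\{\phi_i\}$ and $\{V_j\}$ span the same $\Z_p$-algebra, and we use it to define norms on $H\otimes\Q_p$ and on its endomorphisms.

Put $w=1-q$ and $r=p^{-\delta/p}$. The roots of unity in the disc $|w|\le r$ are exactly the $p$-th ones. Let $\cR$ be the ring of meromorphic functions over $\Q_p$ on this disc with poles only at these points. Let $\|\cdot\|$ be the Gauss norm at radius $r$. We use the elements
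\[
y=-\log q^p,\qquad h_0=\prod_{j=1}^{p-1}(1-q^{-j}).
\]
They are units of $\cR$, with $\|y\|=r^p=p^{-\delta}$ and $\|h_0\|=r^{p-1}$. At $q=1$ their leading terms are $pw$ and $(p-1)!\,w^{p-1}$. At the other $p$-th roots of unity, $h_0=p$. Since $z=w+O(w^2)$, we may define ``filtered'' and $\gr$ using either variable.

Put $\kappa=r^{-M}$ and
\[
W(k)=\max(\kappa^k,\kappa^{2k}/p).
\]
Let $\cO$ be the set of $f\in\End(H)\otimes\cR[\![Q]\!]$ with $\|f_d\|\le W(|d|)$ for all $d$. The function $\log W$ is convex and vanishes at $0$. Hence $\cO$ is a ring, and its elements with $f_0=\mathrm{Id}$ form a group.

\subsection{Estimate for $S_t$}

We take $\Lambda=\Q_p[\![Q]\!]$, with $\Psi^k$ trivial on $\Q_p$.

\begin{lemma}\label{lem:S}
If $|t_d|\le rW(|d|)$ for all $d\ne0$, then $S_t\in\cO$.
\end{lemma}

\begin{proof}
We have $\|1-q^j\|=r$ for $p\nmid j$, and $\|1-q^{pj}\|=|j|_p\,r^p$. Thus $\|(1-q)\cdots(1-q^k)\|\ge r^{3k}$. By Lemma \ref{lem:denom}, $\|S_{\beta,\lambda}\|\le r^{-C_1k}$ for a constant $C_1$. We take $M\ge C_1+1$.

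Write $t$ as a sum of terms $bQ^dV_j$ with $b\in\Q_p$, and use \eqref{eq:schur}. We have $s_\lambda(bQ^d)=s_\lambda(b)Q^{|\lambda|d}$, where $s_\lambda(b)$ is the hook-content polynomial. It lies in $\Z_p$ if $b\in\Z_p$. If $b\notin\Z_p$, then $|s_\lambda(b)|\le(p^{1/(p-1)}|b|)^{|\lambda|}$. In that case $W(|d|)\ge p$, so $W(|d|)=\kappa^{2|d|}/p$.

Consider a term of \eqref{eq:schur} of total degree $k$. Let $e$ be the number of its insertions with $b\notin\Z_p$. Let $k'$ be the degree carried by the curve and by the other insertions. Then its correlator has norm at most $r^{-C_1(k'+e)}$. We bound the norm of the term in four cases.
\begin{itemize}
\item If $e=0$, it is at most $r^{-C_1k}\le\kappa^k$.
\item If $e\ge2$, it is at most $\kappa^{2k}(r^{-C_1}p^{1/(p-1)}/p)^e\le\kappa^{2k}/p$.
\item If $e=1$ and $k'\ge1$, it is at most $r^{-2C_1k'}\kappa^{2(k-k')}/p\le\kappa^{2k}/p$, because $s_{(1)}(b)=b$.
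\item If $e=1$ and $k'=0$, the term is $bQ^dV_j/w$, of norm at most $W(k)$.\qedhere
\end{itemize}
\end{proof}

\subsection{Estimate for $\bL$}

Call a Laurent series in $z$, with coefficients power series in $Q$, \emph{tame} if it becomes integral after substituting $z\to\mu z$ and $Q^d\to\mu'^{|d|}Q^d$ for some $\mu,\mu'\in\mathbb C_p$ of valuation $C/p$ and $C'/p$. Here $C,C'$ are positive constants independent of $p$.

\begin{lemma}\label{lem:L}
{\rm(1)} In the situation of Lemma \ref{lem:S}, $S_t$ is tame, and the coefficient of $Q^d$ in $\bL(\tau_t,z)$ has valuation at least $-C|d|/p$.

{\rm(2)} The coefficients of $Q^d$ in $\bL^{\pm1}$ and $C_a$, for fixed $a$, have valuation at least $-C|d|/p$.
\end{lemma}

\begin{proof}
(1) Put $[p]=(1-q^p)/(1-q)$. By Lemma \ref{lem:denom}, $w^{C|d|}[p]^{C\lfloor|d|/p\rfloor}(S_t)_d$ is holomorphic on the disc. Its norm is at most $\kappa^{2|d|}\le p^{2|d|/p}$. The series $w/z$ and $[p]/p$ become integral units when $z$ is scaled by an element of valuation $1/(p-1)$. Hence $S_t$ is tame. The series $\Delta_+^{\pm1}$ are tame because $b_k$ is $p$-integral for $k<p-1$ and $pb_k$ is always $p$-integral. By Theorem \ref{thm:adelic}(1),
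\[
\Delta_+^{-1}S_t\Delta_+=\big(e^{-\tau_0/z}\bL(\tau_t,z)\big)\cdot(P\Delta_+)
\]
is the Birkhoff factorization of a matrix congruent to $\mathrm{Id}$ modulo $Q$. The recursion computing such a factorization involves no division. So both factors are tame, and the claim follows.

(2) Apply the same argument to $t=\sum t_jV_j$, where the $t_j$ are new variables of degree one with $\Psi^kt_j=t_j^k$. It bounds $\bL(\tau_t,z)$, and hence $\tau_t$, as series in $Q^\beta$ and $t$. We have $\tau_t=\tau_0+t+\cdots$, where the omitted terms involve $Q^\beta$ or are at least quadratic in $t$. Scale $t$ and $\tau_t-\tau_0$ by $\mu$, and $Q^\beta$ by $\mu^{2\omega\cdot\beta}$, with $v(\mu)=C/p$ for large $C$. This makes the change of variables integral with identity linear part in $t$, so its inverse is integral. Hence the coefficient of $Q^\beta\eta^m$ in $\bL(\tau_0+\eta,z)$ has valuation at least $-C(\omega\cdot\beta+|m|)/p$.

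Now put $\eta=\tau(x)-\tau_0$. This class has $\deg\ge2$, so for dimension reasons only $|m|\le C\,\omega\cdot\beta$ occurs when $\beta\ne0$. The term with $\beta=0$ is $e^{\tau(x)/z}$. This proves the bound for $\bL$, and the others follow.
\end{proof}

\subsection{The Poles at $p$-th Roots of Unity}

From now on $m=p$ in the definition of $h(u)$. Put $B=\theta_p\,\sE_y[g]$, where
\[
g(u)=\frac{h_0u}{h(u)}=\frac u{1-e^{-u}}\prod_{j=1}^{p-1}\frac{1-q^{-j}}{1-q^{-j}e^{-u}} .
\]

\begin{lemma}\label{lem:B}
The series $B$ converges to a filtered element of $H\otimes\cR$ with $\|B^{\pm1}\|\le r^{-pn}$. Moreover
\[
\bar B:=\gr B|_{z=1}=\Gp\cdot\exp\big(-c_1(X)\log_p((p-1)!)/p\big).
\]
\end{lemma}

\begin{proof}
The $k$-th derivative of $\log(1-q^{-j}e^{-u})$ at $u=0$ is an integer polynomial of degree at most $k$ in $1/(1-q^{-j})$. That of $\log(u/(1-e^{-u}))$ is $\pm b_k/k$. So for $1\le j\le n$, the coefficient of $\xi_i^j$ in $\log\sE_y[g]$ has the form
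\[
y^{-1}w^{1-j}\sum_{k\ge0}\frac{b_k}{k!}\Big(\frac yw\Big)^kf_{j,k},
\]
with $f_{j,k}$ holomorphic on the disc. For $k<p/2$, both $b_k/k!$ and $f_{j,k}$ have norm at most $1$. In general their product has norm at most $p^{2+k/(p-1)}(k+n)$. Since $y/w$ is holomorphic of norm $r^{p-1}\le p^{-\delta/2}$, the sum converges and has norm at most $1$ for large $p$. This gives the first assertion.

Taking $\gr$ at $z=1$ replaces $y$ by $p$ and $g(u)$ by $\prod_{j=1}^{p-1}(1-u/j)^{-1}$. The resulting series $\log\sE(\xi)$ converges on $p\Z_p$, vanishes at $0$, and satisfies
\[
\sE(\xi)/\sE(\xi-p)=\prod_{j=1}^{p-1}(\xi-j)\big/(p-1)! .
\]
The function $\Gamma_p(\xi)(-(p-1)!)^{-\xi/p}$ has the same properties. The two therefore agree on $p\Z$, and so everywhere on $p\Z_p$.
\end{proof}

Let $\bL^\sharp(Q,z)$ be obtained from $\bL(\tau_t,z)$ by multiplying each monomial of weight $k$ by $p^k$. Thus $\bL^\sharp=\bL(\tau^\sharp,z)$, where $\tau^\sharp/z$ is obtained from $\tau_t/z$ in the same way. Put $\widetilde Q^d=Q^{pd}h_0^{-c(d)}$ and
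\[
\bM=B\,\bL^\sharp(\widetilde Q,y)\cdot B_+^{-1},\qquad B_+=B\,\bL^\sharp(0,y).
\]
The part of $\bM$ of degree at most $k$ depends only on the part of $\tau_t$ of degree at most $k/p$.

\begin{lemma}\label{lem:M}
Let $t$ be as in Lemma \ref{lem:S}.

{\rm(1)} The matrices $B_+^{\pm1}$ and $\bM^{-1}S_t$ have no pole in the disc except at $q=1$. The classes $\bar B^{\pm1}$ are $p$-integral.

{\rm(2)} If $\tau_t/z$ is filtered in degrees at most $k/p$, then in degrees at most $k$ the matrix $\bM$ is filtered and satisfies the bounds defining $\cO$.
\end{lemma}

\begin{proof}
(1) Let $\zeta\ne1$ be a $p$-th root of unity. The operation $\Psi^p$ sends $\Delta$ to $\sE_y[pu/(1-e^{-pu})]$. It sends $\bL(\tau_t,z)$ to $\bL^\sharp(Q',y)$, where $Q'^d=Q^{pd}p^{-c(d)}$. By Theorem \ref{thm:adelic}, $S_t$ equals
\begin{equation}\label{eq:stem}
\theta_p\,\sE_y[pu/h(u)]\,\bL^\sharp(Q',y)
\end{equation}
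times an invertible power series in $y$.

Put $b=p/h_0=1+O(y)$. Then $B=\theta_p\sE_y[pu/h(u)]\,b^{c_1(X)/y}$ and $\widetilde Q^d=b^{c(d)}Q'^d$. By the second equation of \eqref{eq:L}, $B\bL^\sharp(\widetilde Q,y)$ is obtained from \eqref{eq:stem} by replacing the parameter $\tau^\sharp(Q')$ with $\tau^\sharp(\widetilde Q)+c_1(X)\log b$. These parameters differ by a multiple of $y$. By \eqref{eq:pole}, $S_t$ is therefore $B\bL^\sharp(\widetilde Q,y)$ times an invertible power series in $y$. At $Q=0$ this says that $B_+$ is regular and invertible at $\zeta$. It follows that $\bM^{-1}S_t$ is regular there.

Finally, $\gr B_+=\gr B$ and $\|B_+^{\pm1}\|\le r^{-2pn}<p$. Cauchy's inequality gives $|\bar B^{\pm1}|<p$, so these classes are integral.

(2) A monomial $Q^dz^jT$ of $\bL(\tau_t,z)$ of weight $i\ge0$ contributes $p^iQ^{pd}h_0^{-c(d)}y^jT$. Its leading term at $q=1$ again has weight $i$. So $\bM$ is filtered. For $d\neq0$ we have $-j\le C|d|$. Lemmas \ref{lem:L} and \ref{lem:B} then give $\|\bM_{pd}\|\le r^{-C_2p|d|}$ for large $p$, with $C_2$ independent of $M$. We take $M\ge C_2$.
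\end{proof}

\subsection{Gauge Fixing}

When $c(d)$ can be negative, $S_t$ need not be filtered. We now correct this without losing the estimates. Let $\rho\colon H\to\Q$ be the projection to $H^0$.

\begin{proposition}\label{prop:gauge}
There are $t$ as in Lemma \ref{lem:S} and $\widetilde G\in\cO$, with $\widetilde G_0=\mathrm{Id}$ and all $\widetilde G_d$ polynomial in $w$, such that $\tau_t/z$ and $S_t\widetilde G$ are filtered and
\[
\gr(S_t\widetilde G)=\bL(\tau',z)\,G .
\]
Here $\tau'$ has weight $1$, $G$ has weight $0$ and no negative powers of $z$, and they agree with $\tau(x)$ and $\mathrm{Id}$ in degrees less than $p$. If $X$ is not uniruled, then $\rho\circ S_t\widetilde G=\rho$.
\end{proposition}

\begin{proof}
For any $t$ and $\widetilde G$, write $S_t\widetilde G=\Delta\bL(\tau_t,z)P'$ with $P'=P\widetilde G$ regular at $z=0$. In any range of degrees where $\tau_t/z$ and $S_t\widetilde G$ are filtered, $P'$ is filtered too. There the formula for $\gr$ holds with $\tau'=z\gr(\tau_t/z)$ and $G=\gr P'$.

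Suppose that $t$ and $\widetilde G$ have been chosen, and have the required properties, in degrees less than $k$. Set their remaining coefficients to zero for the moment. By Lemmas \ref{lem:S} and \ref{lem:M}, the matrix
\[
\widetilde U=\bM^{-1}S_t\widetilde G
\]
satisfies the bounds of $\cO$ in degrees at most $k$, and its only pole is at $w=0$. Let $|d|=k$. By Cauchy's inequality, \emph{every monomial in the Laurent expansion of $\widetilde U_d$ in $w$ has norm at most $W(k)$}.

Modulo filtered terms, $\widetilde U_dQ^d$ equals $(S_t\widetilde G)_dQ^d$. Modulo filtered terms and terms regular at $w=0$, the latter equals $(\tau_t)_dQ^d/w$, because $\bL(\tau,z)=e^{\tau/z}$ at $Q=0$. So the part of negative weight of both has the form
\[
(\eta/w+T(w))\,Q^d .
\]
Here $\eta$ is the part of $(\tau_t)_d$ with $\deg<1-c(d)$, and $T$ is a polynomial. By the previous paragraph, $|\eta|\le rW(k)$ and $\|T\|\le W(k)$.

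Put $t_d=-\eta$ and $\widetilde G_d=-T$. This adds $t_d/w+\widetilde G_d$ to $(S_t\widetilde G)_d$, and hence adds $t_d$ to $(\tau_t)_d$. It changes no other coefficient of degree at most $k$. So $S_t\widetilde G$ and $\tau_t/z$ become filtered in degree $k$.

If $k<p$, we make one more correction. In this range $\widetilde U=S_t\widetilde G$, and by induction
\[
\gr(S_t\widetilde G)_d=\bL_d+(\tau'_d-\tau(x)_d)/z+G_d .
\]
Thus $G_d$ is the part without negative powers of $z$, and $\tau'_d$ is the coefficient of $z^{-1}$ in the image of $1$. They therefore satisfy the same bounds as $T$ and $\eta$. We subtract $\tau'_d-\tau(x)_d$ from $t_d$, and $G_d(w)$ from $\widetilde G_d$. This completes the induction.

Suppose that $X$ is not uniruled and $\rho(t)=0$. The terms of $S_t$ with $\beta\ne0$ take values in classes supported on proper subvarieties. The terms with $\beta=0$ restrict, at a point of $X$, to the theory of a point with input $0$. Hence $\rho\circ S_t=\rho$. By induction $\rho$ annihilates all the corrections above, and the last assertion follows.
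\end{proof}

\subsection{Proof of Theorem \ref{thm:main1}}\label{ss:proof}

Take $t$ and $\widetilde G$ from Proposition \ref{prop:gauge}. Then $\widetilde U^{\pm1}$ are filtered elements of $\cO$. A monomial of weight $0$ in $\widetilde U_dQ^d$ has exponent at most $C|d|$ in $w$. So $\bar U=\gr\widetilde U|_{z=1}$ satisfies
\[
v(\bar U_d)\ge-(2M+C)\delta|d|/p .
\]
We choose $\delta$ with $(2M+C)\delta\le\varepsilon$. Call a series \emph{$\varepsilon$-bounded} if its coefficients have valuation at least $-\varepsilon|d|/p$. Such series form a ring, which contains $\bar U^{\pm1}$ and $\bar B^{\pm1}$.

From now on we set $z=1$. The leading terms of $y$ and $h_0$ give $\gr\bM=\bar B\,p^{-\deg}\bL(\tau')^\sigma p^{\deg}\bar B^{-1}$. Taking $\gr$ of $S_t\widetilde G=\bM\widetilde U$, we obtain
\[
p^{\deg}\bar B^{-1}F=\bL(\tau')^\sigma\,p^{\deg}\bar B^{-1}\bar U .
\]
By Lemma \ref{lem:B}, $p^{\deg}\Gp^{-1}e^\ell=(e^\ell)^\sigma p^{\deg}\bar B^{-1}$. Hence
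\[
p^{-\deg}\Phi=\big(p^{-\deg}G^\sigma p^{\deg}\big)^{-1}\bar B^{-1}\bar U .
\]

Put $\Xi=\bL^{-1}F$. By Lemma \ref{lem:L}, the coefficients of $F$, $G$ and $\Xi$ have valuation at least $-C|d|/p$. The operation $f\mapsto p^{-\deg}f^\sigma p^{\deg}$ sends a monomial $Q^dz^kT$ of weight $0$ to a unit times $p^kQ^{pd}T$. We have $k\ge0$ in $G$. By \eqref{eq:pole} we have $k\ge-|d|/p$ in $\Xi$. So for large $p$ this operation makes both $G$ and $\Xi$ $\varepsilon$-bounded. For $G$, this proves the theorem. \qed

\medskip
Let $A_a=F^{-1}(\partial_a+\bar a)F$ be the connection matrices in the frame $F$, and put $U=p^{-\deg}\Xi^\sigma\Phi$. We record what will be needed.

\begin{corollary}\label{cor:U}
{\rm(1)} The matrices $U^{\pm1}$ and $A_a$ are $\varepsilon$-bounded, and $c(d)\le n+1$ on the support of $A_a$.

{\rm(2)} We have $p^{\deg}\Gp^{-1}e^\ell F=(e^\ell\bL)^\sigma p^{\deg}U$.

{\rm(3)} On the support of $\Xi-\mathrm{Id}$ we have $|d|\ge p$ and $c(d)\le n+|d|/p$.

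{\rm(4)} If $X$ is not uniruled, then $U^{\pm1}$ preserve $H^{>0}=\ker\rho$.
\end{corollary}

\begin{proof}
Parts (2) and (3), and the bound on $U$, follow from the proof above. Differentiating (2) gives
\[
A_a=U^{-1}\partial_aU+U^{-1}\big(p\cdot p^{-\deg}C_a^\sigma p^{\deg}\big)U .
\]
Since $C_a$ has weight $1$, the matrix in brackets is a sum of terms $(C_a)_dQ^{pd}$ times units. So $A_a$ is $\varepsilon$-bounded. Before we set $z=1$, $A_a$ has weight $1$ and no negative powers of $z$; this gives the bound on $c(d)$. Part (4) follows from (2), because $\rho F=\rho\bL=\rho$.
\end{proof}

\section{Frobenius Structure on Formal Flat Sections}

\subsection{Definitions}

Let $A\in N_{\mathbb R}^\vee$ have ample divisor component and positive remaining components. We say that $D=A-c$ is \emph{generic} if it is injective on $N$. The field $\K_D$ consists of the series $\sum_{d\in N}f_dQ^d$ that have only finitely many terms with $D\cdot d$ below any given bound. It contains the entries of $C_a$. We set
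\[
\cV_D=\{R\colon H\to\K_D[\log Q]\mid\partial_aR=R\circ C_a\text{ for all }a\}.
\]
This is a $\Q$-vector space of dimension at most $\dim H$. The operator $N_a$ is the $\K_D$-linear derivation with $N_a\log Q^d=a\cdot d$. The coefficient $R_d$ is a polynomial in $\log Q$, and $v(R_d)$ is the least valuation of its coefficients.

Since $\bar a\bL=\bL C_a-\partial_a\bL$, a class $\Gamma$ belongs to $\cF_D$ if and only if $\Gamma\circ\bL$ has entries in $\K_D$.

\subsection{Estimate for Flat Sections}

\begin{lemma}\label{lem:R}
There is a neighborhood $\Omega$ of $D$ such that the following hold for $R\in\cV_D$.

{\rm(1)} If $R_d\ne0$, then $D\cdot d\ge-C$ and $D'\cdot d\ge\frac12D\cdot d-C$ for all $D'\in\Omega$.

{\rm(2)} For large $p$, we have $v(R_d)\ge-\frac1{10}\max(D\cdot d,0)$ for all $d$.
\end{lemma}

\begin{proof}
Let $a$ run over a basis of $N^\vee$. Write $\partial_a^kR=R\circ C_a^{(k)}$. The matrices $C_a^{(k)}$ satisfy a linear relation whose coefficients are polynomials in their entries. Dividing it by a monomial, we get an operator
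\[
\chi_a(\partial_a)+\sum_{D\cdot e>0}Q^eP_{a,e}(\partial_a),\qquad\chi_a\ne0,
\]
that annihilates $R$. Up to a fixed shift, the exponents $e$ lie in $N_+$ and have $c(e)\le C$. Hence $\|e\|\le C\,D\cdot e$ for a fixed norm on $N_{\mathbb R}$. Lemma \ref{lem:L} gives $v(P_{a,e})\ge-C\,D\cdot e/p$. The equations read
\[
\chi_a(a\cdot d+N_a)R_d=-\sum_eP_{a,e}(a\cdot(d-e)+N_a)R_{d-e}.
\]
The set $Z$ of $d$ with $\chi_a(a\cdot d)=0$ for all $a$ is finite. Outside $Z$ we can solve one of the equations for $R_d$. So $R_d$ is a sum over chains which start in $Z$ and reach $d$ by steps $e$. This proves (1).

At each point $d'\notin Z$ of a chain, use the $a$ for which $v(\chi_a(a\cdot d'))$ is least, and call this value $\nu(d')$. Solving at $d'$ lowers valuations by at most $C\nu(d')$. For large $p$, the points with $\nu>C(j-1)$ lie in at most $C$ cosets of $p^jN$. If two points of a chain lie in the same coset, their $D$-degrees differ by at least $p^j/C$. Also $\nu(d')\le C\log(D\cdot d+C)/\log p$. So the total loss along a chain is at most
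\[
C\big((D\cdot d+C)/p+\log(D\cdot d+C)/\log p\big).
\]
For large $p$ this is less than $\max(1,D\cdot d/10)$. Since valuations are integers, (2) follows.
\end{proof}

Shrink $\Omega$ and choose $\varepsilon$ so that $\varepsilon|d|\le A'\cdot d/10$ for all $d\in N_+$ and all $D'=A'-c\in\Omega$. We apply Theorem \ref{thm:main1} with this $\varepsilon$. Consider the Gauss valuation
\[
v_{A'}\Big(\sum f_dQ^d\Big)=\min_d\big(v(f_d)+A'\cdot d/p\big)
\]
on series indexed by $N$ for which this expression tends to infinity. Extend it by giving the symbols $\log Q$ valuation $-1$. We have $v_{A'}(U^{\pm1})=0$. By Lemma \ref{lem:R}, the product
\[
R^\sharp=R^\sigma\,p^{\deg}\,U
\]
converges for all these valuations, and
\begin{equation}\label{eq:norm}
v_{A'}(R^\sharp)=\min_{d,i}\big(v(R_d(\phi_i))+D'\cdot d+\deg\phi_i\big).
\end{equation}
By Corollary \ref{cor:U}(2), $\partial_aR^\sharp=R^\sharp A_a$. So far $R^\sharp$ is only an analytic solution on a thin polyannulus. We have to show that it is again a formal series of the same type as $R$.

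\subsection{Transfer}

We use the following facts on differential modules over $p$-adic annuli \cite{Kedlaya}. Let $f_1\ge f_2\ge\cdots\ge0$ be the valuations of the intrinsic subsidiary radii, as functions of the valuation $v(u)$ of the coordinate.
\begin{itemize}
\item[(a)] The sums $f_1+\dots+f_i$ are convex (Theorem 11.3.2).
\item[(b)] The positive numbers among the $f_i-1/(p-1)$ are the positive slopes of the Newton polygon of the operator in $u\partial_u$ attached to a cyclic vector (Theorem 6.5.3).
\item[(c)] If $f_1<p/(p-1)$, pullback by $u\mapsto u^p$ divides each $f_i$ by $p$ (Section 10.4).
\item[(d)] If $f_1+\dots+f_i$ is affine and $f_i>f_{i+1}$ on an open annulus, the module splits accordingly (Theorem 12.4.2).
\item[(e)] If all $f_i$ vanish on an open annulus, and the exponents have non-Liouville differences, then $u\partial_u$ acts by a constant matrix in some basis (Theorem 13.6.1). The exponents can be read off on any subannulus.
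\end{itemize}

\begin{proposition}\label{prop:transfer}
Let $D'=A'-c\in\Omega$ be rational and non-zero. For large $p$, the function $D'\cdot d$ is bounded below on the support of $R^\sharp$.
\end{proposition}

\begin{proof}
Let $a=kD'$, with $k>0$, be primitive in $N^\vee$. We view $\partial_a+C_a$ as a formal connection in one variable over the function field of the torus with character group $\ker a$. Let $\lambda_1\ge\dots\ge\lambda_j>0$ be its positive formal slopes.

Its regular exponents are algebraic numbers. Indeed, by flatness the derivations in the other directions act on its formal solutions. If an exponent were not constant, they would raise the logarithmic degree of a solution without bound.

Choose a complete algebraically closed field containing a point $Q_0$ of the torus that induces the valuation $v_{A'}$. Substitute $Q^d=Q_0^du^{a\cdot d}$ and write $v(u)=s/(kp)$. Then
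\[
v(Q^d)=(A'+sD')\cdot d/p,\qquad v(\sigma(Q^d))=(1+s)\,D'\cdot d .
\]
By Corollary \ref{cor:U}(1), for a small $s_0>0$ the matrices $U^{\pm1}$ converge on the annulus $|s|<s_0$. Since $c(d)$ is bounded above on its support, $A_a$ converges on the whole punctured disc $s>-s_0$ and has a pole of finite order at $u=0$.

Let $\mathcal M$ be the module $u\partial_u+A_a$ on the punctured disc. On the annulus, $p^{\deg}U$ identifies $\mathcal M$ with the pullback, under $u\mapsto u^p$, of a module $\mathcal M'$. The latter is $\partial_a+C_a$ at the Gauss points $(1+s)D'$.

We first compute the radii of $\mathcal M'$. Choose a cyclic vector over $\Q[N]$, independent of $p$, and clear denominators in its operator. By Lemma \ref{lem:L}(2), for large $p$ each coefficient of this operator has the valuation of its initial form on the annulus. So (b) gives
\[
f_i(\mathcal M')=(1+s)\lambda_i/k+1/(p-1)\qquad(1\le i\le j).
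\]
The formal regular solutions converge on the annulus. To see this, note that the recursion for their $l$-th coefficient divides by values of the indicial polynomial at $\alpha+1,\dots,\alpha+l$, with $\alpha$ algebraic. This costs at most $C(l/p+\log l+1)$, whereas the $l$-th monomial has valuation $(1+s)l/k$. These solutions give a quotient of $\mathcal M'$ of corank $j$ with a constant connection matrix. Hence the remaining $f_i(\mathcal M')$ are constant.

Conjugate $C_a$ by $\mu^{\deg}$, where $v(\mu)=1-\eta$ for a small fixed $\eta>0$. The valuation of its $d$-th term becomes at least
\[
(1+s)A'\cdot d-(s+\eta)c(d)-C|d|/p-(1-\eta)\ge-(1-\eta).
\]
So $f_1(\mathcal M')<p/(p-1)$, and (c) applies. On the annulus, $f_i(\mathcal M)$ therefore has slope $\lambda_i$ in $v(u)$ for $i\le j$, and is constant for $i>j$.

By Corollary \ref{cor:U}(3), $\Xi$ is an invertible formal power series in $u$. So the formal slopes of $\mathcal M$ at $0$ are also the $\lambda_i$. By (b), as $v(u)\to\infty$ the function $f_i(\mathcal M)$ has slope $\lambda_i$ for $i\le j$ and is bounded for $i>j$. The slopes are thus the same at both ends. By (a), every $f_i(\mathcal M)$ is affine on the whole punctured disc.

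By (d), $\mathcal M=\mathcal M_0\oplus\mathcal M_1$, where all $f_i$ vanish for $\mathcal M_0$ and none vanishes for $\mathcal M_1$. The exponents of $\mathcal M_0$ are algebraic, as we saw on the annulus. By (e), $\mathcal M_0$ has a constant connection matrix. Now $R^\sharp$ is a solution of $\mathcal M$ on the annulus, polynomial in $\log u$. It vanishes on $\mathcal M_1$, so it extends analytically to the punctured disc.

It remains to exclude an essential singularity. Let $\sum_{l\in\Z}g_l(\log u)u^l$ be the value of $R^\sharp$ on a cyclic vector of $\mathcal M$ at $0$. If $l$ is below all integer roots of the indicial polynomial, the differential equation expresses $g_l$ through the $g_{l'}$ with $l'<l$. The roots are algebraic. So, iterating, we get $|g_l|\le\sup_{i\ge i_0}K^i|g_{l-i}|$ for every $i_0$, with $K$ independent of $i_0$. Convergence on the punctured disc implies $K^i|g_{l-i}|\to0$. Hence $g_l=0$, and $R^\sharp$ has a pole of finite order.
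\end{proof}

\begin{proposition}\label{prop:phi}
For large $p$, the formula $\varphi(R)=R^\sharp\,\Xi^{-1}$ defines an automorphism of $\cV_D\otimes\Q_p$. It satisfies $N_a\varphi=p\varphi N_a$ and
\begin{equation}\label{eq:phiG}
\varphi(R_\Gamma)=R_{\Gamma\circ p^{\deg}\Gp^{-1}}\qquad(\Gamma\in\cF_D).
\end{equation}
Moreover, $D'\cdot d\ge-C$ on the support of $R^\sharp$ for $D'\in\Omega$. For fixed $d$ and large $p$ we have $\varphi(R)_d=R^\sharp_d$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:transfer} to a basis of $\cV_D$, and to finitely many $D'$ whose convex hull contains $D$ in its interior. It shows that $R^\sharp$ has finitely many terms below any $D$-degree. So $R^\sharp\Xi^{-1}$ is defined and solves the equations of $\cV_D$ over $\Q_p$. Expanding its coefficients in a $\Q$-basis of $\Q_p$ shows that it lies in $\cV_D\otimes\Q_p$.

The map $\varphi$ is injective since $U$ is invertible. The relation with $N_a$ follows from the action of $\sigma$ on logarithms, and \eqref{eq:phiG} follows from Corollary \ref{cor:U}(2). Finally $R^\sharp=\varphi(R)\Xi$, and $\Xi-\mathrm{Id}$ has $D'$-degree at least $p/C$. The last two assertions follow from Lemma \ref{lem:R}(1), whose constants do not depend on $p$.
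\end{proof}

\section{Weights}

\subsection{The Fixed Part}\label{ss:fixed}

\begin{proof}[Proof of Theorem \ref{thm:main3}(1)]
The class $\Gp$ is $p$-integral by Lemmas \ref{lem:B} and \ref{lem:M}. Write $\log\Gp=\sum_{k\ge1}\gamma_k$ with $\deg\gamma_k=k$, and put
\[
g=\exp\sum_{k\ge1}\frac{p^k}{1-p^k}\gamma_k .
\]
Then $g\equiv1$ modulo $p$, and $p^{\deg}\Gp^{-1}=g^{-1}p^{\deg}g$. By \eqref{eq:phiG}, the subspace $(\cF_D\otimes\Q_p)\circ g^{-1}$ is stable under $p^{\deg}$, so it is graded. Hence the reduction of $\cF_D$ modulo $p$ is graded for every large $p$. This implies that $\cF_D$ is graded.
\end{proof}

\subsection{Supports}\label{ss:support}

We treat two cases together. For any $X$ we may take $H'=H$ and $m=0$. If $X$ is not uniruled, we may also take $H'=H^{>0}$ and $m=1$. In both cases $U^{\pm1}$ preserve $H'$. So \eqref{eq:norm} also holds for the restrictions of $R^\sharp$ and $R$ to $H'$.

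\begin{proof}[Proof of Theorem \ref{thm:main3}(2)]
We show that, for all $D'\in\Omega$ and all $\phi_i\in H'$,
\begin{equation}\label{eq:supp}
R_d(\phi_i)\ne0\quad\Longrightarrow\quad D'\cdot d+\deg\phi_i\ge m .
\end{equation}
By continuity we may assume that the minimum of $D'\cdot d+\deg\phi_i$ over such pairs is attained at a unique $d=d_0$.

By Lemma \ref{lem:R}, for large $p$ the minimum in \eqref{eq:norm} is attained at $d_0$ for all classes near $A'$. So $v_{A'}(R^\sharp|_{H'})$ is locally an affine function of $A'$ with gradient $d_0$. By definition it is also a locally finite minimum of affine functions with gradients $d/p$, for $d$ in the support of $R^\sharp$. Hence $pd_0$ belongs to this support. Proposition \ref{prop:phi} gives $D'\cdot d_0\ge-C/p$. Since $d_0$ does not depend on $p$, we conclude that $D'\cdot d_0\ge0$. So the minimum is at least $m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
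Take $I=\emptyset$ and $\Gamma=\int_X\gamma\cup(\,\cdot\,)$. By hypothesis $c(\beta)$ is bounded above on the support of $\Gamma\circ\bL$. So $\Gamma\in\cF_D$ for every generic $D$. By Theorem \ref{thm:main3}(1), the same holds for each homogeneous component $\gamma'$ of $\gamma$. Given $\alpha$ and $\beta$, the invariant $\langle\alpha,\gamma'\psi^k\rangle_{0,2,\beta}$ can be non-zero for only one $k$. If it is non-zero, Theorem \ref{thm:main3}(2) gives $A\cdot\beta-c(\beta)\ge-\deg\alpha$. Now let $A$ tend to $0$.
\end{proof}

\subsection{Small Slopes}\label{ss:slopes}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $D'=A'-c\in\Omega$ be close to $D$. Let $\cV^+\subset\cV_D$ consist of the $R$ with $R_d|_{H'}=0$ whenever $A'\cdot d<0$. We claim that $\varphi$ preserves $\cV^+\otimes\Q_p$ and has slopes at least $m+1$ on the quotient.

Fix $R\in\cV_D$ and $d$ with $A'\cdot d<0$. For large $p$,
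\[
\varphi(R)_d=R^\sharp_d=\sum_e(p!)^{-c(e)}\,R_e^\sigma\,p^{\deg}\,U_{d-pe},
\]
where $\sigma$ acts on the logarithms in $R_e$. Only those $e$ with $d-pe\in N_+$ occur, and they have $A'\cdot e<0$. In particular the sum vanishes on $H'$ if $R\in\cV^+$.

Consider a term coming from $R_e(\phi_i)\ne0$ with $\phi_i\in H'$. Put $l=\deg\phi_i-c(e)$. By \eqref{eq:supp}, $l\ge m-A'\cdot e$. Hence the integer $l$ is at least $m+1$, and
\[
v(U_{d-pe})\ge-A'\cdot(d-pe)/(10p)\ge-l/10 .
\]
We also have $D'\cdot e\le l$. By Lemma \ref{lem:R}(1), $D\cdot e\le3l$ for all but finitely many $e$, and those $R_e$ are integral for large $p$. So Lemma \ref{lem:R}(2) gives $v(R_e)\ge-3l/10$. The term therefore has valuation at least $3l/5>m$. It follows that $v(\varphi(R)_d|_{H'})\ge m+1$.

Finitely many of the coefficients $R_d|_{H'}$ embed $\cV_D/\cV^+$ in a coordinate space. For large $p$, the lattice of vectors with $p$-integral coordinates is spanned by any fixed rational basis. We have shown that $\varphi$ maps this lattice into $p^{m+1}$ times itself. This proves the claim.

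Apply the claim to finitely many $A'$ whose convex hull contains $A$ in its interior. Let $R\in\cV_D\otimes\Q_p$ lie in the part of slope less than $m+1$. Then $R|_{H'}$ is supported where all these $A'$ are non-negative. If $m=1$ the same holds for $R(1)$, because $\partial_aR(1)=R(\bar a+\partial_a\tau(x))$. So $R$ has finitely many terms below any $A$-degree, and the product $R\circ(e^\ell\bL)^{-1}$ is defined. It is annihilated by every $\partial_a$, so $R=R_\Gamma$ for some $\Gamma\in\cF_D\otimes\Q_p$.

By \eqref{eq:phiG}, $\varphi$ is triangular on the graded space $\cF_D\otimes\Q_p$, with eigenvalue $p^j$ on $\cF_D\cap H_{2j}(X)$. The case $m=0$ shows that all slopes are non-negative. The case $m=1$ gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:div}]
Since $X$ is not uniruled, $R_{[\mathrm{pt}]}=\rho$, and this solution has slope $0$. The operator $N_a$ lowers slopes by one. So if $\rho\in N_a\cV_D$, then $\rho=N_aR$ for some $R$ of slope $1$. By Theorem \ref{thm:main2}, there is $\Gamma\in\cF_D\cap H_2(X)$ with $N_aR_\Gamma=\Gamma(a)\rho\ne0$.

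Let $D\cdot\beta<0$. By the divisor equation, the coefficient of $Q^\beta$ in $R_\Gamma(\omega)$ is $(\omega\cdot\beta)\,\Gamma(E_\beta)$. It vanishes by Theorem \ref{thm:main3}(2). Hence $\Gamma(a)=0$, a contradiction.
\end{proof}

\subsection{Examples}

\begin{example}
For the small quantum cohomology of $\mathbb P^n$, with hyperplane class $\xi$, we have $\bL1=\sum_dQ^d\prod_{k=1}^d(\xi+k)^{-n-1}$. The coefficient of $Q^p$ has high powers of $p$ in its denominator. Let $\sE$ be the function in the proof of Lemma \ref{lem:B}, so that $\bar B=\sE(\xi)^{n+1}$. Then
\[
\prod_{k=1}^p\frac1{\xi+k}=\frac{\sE(\xi)}{\sE(\xi+p)}\cdot\frac1{p!\,(\xi/p+1)} .
\]
The $(n+1)$-st power of the last factor is the coefficient of $Q^p$ in $p^{-\deg}(\bL1)^\sigma$. This is the first cancellation behind Theorem \ref{thm:main1}, and it shows how $\Gamma_p$ enters.
\end{example}

\begin{example}\label{ex:needed}
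Suppose that $X$ has no rational curves. Take a single bulk variable $x$, attached to a class $\phi$ with $\deg\phi=j\ge2$. Then $\bL=e^{x\phi}$. Without any correction we would get
\[
p^{-\deg}\Phi=\bar B^{-1}\exp\Big(\Big(x-\frac{((p-1)!)^{j-1}}p\,x^p\Big)\phi\Big).
\]
The coefficient of $x^p$ has valuation $-1$, which violates the estimate of Theorem \ref{thm:main1} for $\varepsilon<1$. It is removed by the gauge transformation
\[
\exp\Big(\frac{((p-1)!)^{j-1}}p\,x^pz^{(p-1)(j-1)-1}\phi\Big).
\]
\end{example}

\begin{example}
Let $X$ be the blowup of a point on a variety $Y$ of dimension $n\ge2$ with $K_Y$ nef. Let $E$ be the exceptional divisor and $\beta$ the class of a line in it. The coefficient of $Q^\beta$ in $\bL1$ is $E/(1-E)^n$, so $E_\beta=E$. If $A\cdot\beta<n-1$, then $D\cdot\beta<0$, and Corollary \ref{cor:div} shows that $R_{[\mathrm{pt}]}\notin N_E\cV_D$. This is what the decomposition of \cite{Iritani} leads one to expect, since $E$ is not a divisor class on $Y$. The corollary applies equally when a divisor $E_\beta$ is contracted to a singularity for which no decomposition theorem is available.
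\end{example}

\end{document}
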